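\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{{\bf e}}
\newcommand{\K}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Rigidity for magnetic flows and thermostats]{Burago--Ivanov type rigidity for magnetic flows and thermostats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a particle moving on an arbitrary Riemannian $n$-torus in a magnetic field and a potential thermostatted field. For every speed above Ma\~n\'e's critical value, and for almost every other speed, the absence of conjugate points forces the magnetic field to vanish and the metric, rescaled by the potential, to be flat. This proves a conjecture of Bialy outside a closed null set of speeds. For fields that are only locally potential we show that rigidity, known on the 2-torus, fails on the 3-torus.
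\end{abstract}

\maketitle

\section{Introduction and statement of the results}
A Riemannian torus without conjugate points is flat. This is due to E.~Hopf \cite{H} in dimension two and to Burago and Ivanov \cite{BI} in general. Bialy \cite{B} showed that a nonzero magnetic field on a conformally flat torus always creates conjugate points, and conjectured that conformal flatness is not needed. Assylbekov and Dairbekov \cite{AD} treated the 2-torus with both a magnetic field and a Gaussian thermostat. They proved that there are no conjugate points exactly when the magnetic field vanishes and the conformal metric in which the external field is divergence free is flat. Hopf's integral inequality was later extended to magnetic flows in any dimension \cite{AMT} and to arbitrary velocity dependent forces on surfaces \cite{EM}. In dimension $n\ge3$ the inequality does not decide Bialy's conjecture, since the total scalar curvature of a torus may be negative. Here we deal with arbitrary metrics in all dimensions.

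Let $(M,g)$ be a Riemannian manifold of dimension $n\ge2$ with unit sphere bundle $SM$. Let $\sigma$ be a 2-form and $\e$ a vector field on $M$; all data are smooth. Define $\Omega$ and $\theta$ by $\sigma(v,w)=\langle\Omega v,w\rangle$ and $\theta(v)=\langle\e,v\rangle$. The {\it geodesics of the thermostat} $(M,g,\sigma,\e)$ are the unit speed solutions of
\begin{equation}\label{thermo}
D_t\dot\gamma=\Omega\dot\gamma+\e-\langle\e,\dot\gamma\rangle\dot\gamma .
\end{equation}
For $n=2$ this is the system of \cite{AD}. Let $\gamma_v$ be the solution with $\dot\gamma_v(0)=v$. The thermostat {\it has no conjugate points} if, for each $o\in M$, the map
\begin{equation}\label{exp}
E:(0,\infty)\times S_oM\to M,\qquad E(t,v)=\gamma_v(t),
\end{equation}
is a local diffeomorphism.

If $\e=0$ and $d\sigma=0$, we speak of the {\it magnetic system} $(M,g,\sigma)$. Motion with speed $s$ in the field $\sigma$ is the same as motion with unit speed in the field $\sigma/s$. A thermostat is {\it locally Hamiltonian} if $d\theta=0$ and $d\sigma+\theta\wedge\sigma=0$. It is {\it Hamiltonian} if, in addition, $\e=-\nabla U$ for some $U\in C^\infty(M)$. In that case $e^{-U}\sigma$ is closed, and for $M=\T^n$ we define {\it Ma\~n\'e's critical value}
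$$
s_0=\inf\Big\{\max_{\T^n}e^{U}|\alpha|\ :\ \alpha\text{ is a 1-form on }\T^n,\ d\alpha=e^{-U}\sigma\Big\}\in[0,\infty].
$$
It is finite if and only if $e^{-U}\sigma$ is exact. Our main result is the following.

\begin{Theorem}\label{A}
Let $(\T^n,g,\sigma,-\nabla U)$ be a Hamiltonian thermostat. There is a closed subset $\mathcal E$ of $(0,\infty)$, of Lebesgue measure zero and containing no $s>s_0$, with the following property. For every $s>0$ outside $\mathcal E$, the thermostat $(\T^n,g,\sigma/s,-\nabla U)$ has no conjugate points if and only if $\sigma=0$ and the metric $e^{-2U}g$ is flat.
\end{Theorem}

Finsler tori without conjugate points are far from rigid \cite{CK,Ch}. However, the geodesics of a Randers metric $|v|-\alpha(v)$, where $|\alpha|<1$, are those of the magnetic system with $\sigma=d\alpha$, up to parametrization. Here $s_0<1$, so we obtain

\begin{Corollary}
A Randers metric $|v|_g-\alpha(v)$ on $\T^n$ has no conjugate points if and only if $g$ is flat and $\alpha$ is closed.
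\end{Corollary}

The next theorem has no restriction on the speed. We state it for magnetic systems, to which Hamiltonian thermostats reduce by a time change. Lift $g$ and $\sigma$ to $\R^n$, choose a primitive $\alpha$ of $\sigma$ there, and define the {\it action} of a curve $c$ in $\R^n$ by
$$
A(c)=\operatorname{length}(c)-\int_c\alpha .
$$
A magnetic geodesic is {\it minimizing} if each segment of its lift has the least action among curves with the same endpoints. This does not depend on the choice of $\alpha$. Let $F$ be the generator of the flow on $S\T^n$. The system is {\it stable} (see \cite{CFP}) if there is a 1-form $\lambda$ on $S\T^n$ with $\lambda(F)>0$ and $i_Fd\lambda=0$. Energy levels of contact type are examples.

\begin{Theorem}\label{B}
Suppose that a magnetic system $(\T^n,g,\sigma)$ satisfies one of the following conditions:
\begin{itemize}
\item[(a)] all magnetic geodesics are minimizing;
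\item[(b)] it has no conjugate points and is stable;
\item[(c)] there is a constant $C$ such that the normal component $y$ of every Jacobi field vanishing at $0$ satisfies $|y(\tau)|\le C|y(t)|$ for $0\le\tau\le t$.
\end{itemize}
Then $\sigma=0$ and $g$ is flat.
\end{Theorem}

Condition (c) holds if the magnetic sectional curvature of \cite{AMT} is nonpositive. Condition (a) holds if $S\T^n$ is a union of $C^1$ Lagrangian graphs, that is, graphs of unit vector fields $Z$ with $d\langle Z,\cdot\rangle=\sigma$. Indeed, $\langle Z,\cdot\rangle-\alpha$ is then exact on $\R^n$, so the integral curves of $Z$ minimize $A$. Compare \cite[Theorem 3]{B}.

Bialy's conjecture in full says that $\mathcal E$ can be taken empty, and we do not prove this. By Theorem \ref{B}, what remains is to show that for every $s\le s_0$ the absence of conjugate points implies that all orbits are minimizing. This is closely related to Ma\~n\'e's question whether every energy level below the critical value of the universal cover has conjugate points. For Lagrangian systems Contreras \cite{C} answered that question for almost every level.

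In dimension two, the theorem of \cite{AD} requires nothing of $\e$. In dimension three both of its conclusions fail once the potential of $\e$ is allowed to be multivalued.

\begin{Theorem}\label{C}
Let $M$ be a closed connected oriented 3-manifold with $H^1(M,\R)\neq0$, for instance $M=\T^3$. There is a locally Hamiltonian thermostat $(M,g,\sigma,\e)$ without conjugate points such that $\sigma$ is closed and not identically zero, and $g$ is not locally conformally flat.
\end{Theorem}

Our proof of rigidity does not integrate the Riccati equation. From \cite{BI} we take the idea of comparing time averages of calibrating 1-forms with their mean square over the sphere bundle. There the comparison is made through the John ellipsoid of the stable norm. In the magnetic case the stable norm need not be symmetric, and action differs from length by an unknown flow invariant function. We use instead an orthogonal decomposition in $L^2(S\T^n)$, which controls this function as well.

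Section 2 reduces Hamiltonian thermostats to magnetic systems. Section 3 contains the Jacobi equation and the Gauss lemma. In Section 4 we pass from the absence of conjugate points to minimality, and in Section 5 from minimality to calibrating forms. Theorems \ref{A} and \ref{B} are proved in Section 6, and Theorem \ref{C} in Section 7.

\section{Conformal change of a thermostat}
We recall a standard computation (cf.\ \cite{AD,W}). Let $g_1=e^{-2U}g$. If $T$ is the $g$-unit tangent of a curve, then $T_1=e^UT$ is its $g_1$-unit tangent, and
$$
\nabla^{g_1}_{T_1}T_1=e^{2U}\big(\nabla_TT+\nabla U-\langle\nabla U,T\rangle T\big).
$$
Hence, up to parametrization, the geodesics of $(g,\sigma,\e)$ are those of
\begin{equation}\label{change}
(g_1,\sigma_1,\e_1)=\big(e^{-2U}g,\ e^{-U}\sigma,\ e^{2U}(\e+\nabla U)\big).
\end{equation}
The two maps \eqref{exp} differ by a diffeomorphism of their domains, so one thermostat has no conjugate points exactly when the other has none. On a noncompact manifold the same is true if $E$ is considered on the open set where it is defined.

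For a Hamiltonian thermostat, \eqref{change} is a magnetic system, and it has the same critical value $s_0$. It therefore suffices to prove Theorem \ref{A} for $U=0$.

\section{Preliminaries on magnetic systems}
In Sections 3--6, $(\T^n,g,\sigma)$ is a magnetic system on $\T^n=\R^n/\Z^n$, with flow $\phi_t$ on $S\T^n$. We take $o\in\R^n$ and regard $E$ as a map to $\R^n$. The letter $C$ stands for various positive constants.

\subsection{Jacobi fields}
A {\it Jacobi field} along a magnetic geodesic $\gamma$ is the variation field of a family of unit speed magnetic geodesics. Write it as $J=x\dot\gamma+y$ with $y\perp\dot\gamma$. For normal fields put $y'=(D_ty-\frac12\Omega y)^\perp$, where $\perp$ denotes projection to $\dot\gamma^\perp$. This is a metric connection on the normal bundle of $\gamma$, and we trivialize that bundle by a parallel orthonormal frame. Then
\begin{equation}\label{jacobi}
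\dot x=\langle y,\Omega\dot\gamma\rangle,\qquad y''+\K y=0,
\end{equation}
where, with $v=\dot\gamma$,
\begin{equation}\label{curv}
\K y=R(y,v)v-(\nabla_y\Omega)v+\tfrac12\big((\nabla_v\Omega)y\big)^\perp
+\tfrac34\langle y,\Omega v\rangle\Omega v-\tfrac14(\Omega^2y)^\perp .
\end{equation}
The first equation in \eqref{jacobi} says that $\langle D_tJ,\dot\gamma\rangle=0$. The second is \cite[Proposition 3.1]{AMT}, and holds for a magnetic system on any manifold. The operator $\K$ is symmetric, because $\langle\K y,z\rangle-\langle\K z,y\rangle=d\sigma(v,y,z)=0$. On the torus it is uniformly bounded.

For $\eta\in T_v(S_o\R^n)=v^\perp$, let $(x,y)$ solve \eqref{jacobi} along $\gamma_v$ with $x(0)=0$, $y(0)=0$ and $y'(0)=\eta$. Then
\begin{equation}\label{dE}
d_{(t,v)}E(\tau,\eta)=(\tau+x(t))\dot\gamma_v(t)+y(t).
\end{equation}
Thus there are no conjugate points if and only if no nontrivial solution of $y''+\K y=0$ vanishes twice. By the classical Jacobi theory, this holds if and only if, along every magnetic geodesic, the index form
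$$
I(z,\zeta)=\int_\R\big(\langle z',\zeta'\rangle-\langle\K z,\zeta\rangle\big)\,d\tau
$$
is nonnegative on continuous, piecewise smooth, compactly supported normal fields. A negative value of $I$ persists under a small change of $\sigma$. Hence the set of $s$ for which $(\T^n,g,\sigma/s)$ has no conjugate points is closed in $(0,\infty)$.

We need two estimates familiar from the Riemannian case.

\begin{Lemma}\label{estimates}
If there are no conjugate points, then every solution of $y''+\K y=0$ with $y(0)=0$ satisfies
$$
|y'(0)|+|y'(t)|\le C|y(t)|\qquad\text{for }t\ge1,
$$
where $C$ depends only on $\sup\|\K\|$.
\end{Lemma}

\begin{proof}
Put $z=y$ on $[0,t]$, $z(\tau)=(t+1-\tau)y(t)$ on $[t,t+1]$, and $z=0$ elsewhere. Integration by parts gives
$$
I(z,z)\le|y'(t)||y(t)|+C|y(t)|^2.
$$
Since $I\ge0$, we have $I(z,\zeta)^2\le I(z,z)I(\zeta,\zeta)$ for all $\zeta$. Let $\chi(\tau)=\max(0,1-|\tau|)$.

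For $\zeta(\tau)=\chi(\tau-t)y'(t)$ we have $I(z,\zeta)\ge|y'(t)|^2-C|y'(t)||y(t)|$ and $I(\zeta,\zeta)\le C|y'(t)|^2$. It follows that $|y'(t)|\le C|y(t)|$, and hence that $I(z,z)\le C|y(t)|^2$.

For $\zeta(\tau)=\chi(\tau)y'(0)$ we have $I(z,\zeta)=-|y'(0)|^2$ and $I(\zeta,\zeta)\le C|y'(0)|^2$. This gives $|y'(0)|\le C|y(t)|$.
\end{proof}

\subsection{Gauss lemma}
Magnetic geodesics are the unit speed extremals of $A$. Put $a(t,v)=A(\gamma_v|_{[0,t]})$. By the first variation formula,
\begin{equation}\label{gauss}
da(\xi)=\langle\dot\gamma_v(t),dE(\xi)\rangle-\alpha(dE(\xi)).
\end{equation}
Consequently, if $\hat c=(t,v):[0,1]\to(0,\infty)\times S_o\R^n$ is absolutely continuous and $c=E\circ\hat c$, then
\begin{equation}\label{calib}
A(c)-a(\hat c(1))+a(\hat c(0))=\int_0^1\big(|\dot c|-\langle\dot\gamma_v(t),\dot c\rangle\big)\ge0 .
\end{equation}
If there are no conjugate points, equality holds only when $v$ is constant and $t$ is nondecreasing along $\hat c$.

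\section{Magnetic systems without conjugate points}
In this section we establish the following

\begin{Theorem}\label{minimal}
{\rm(i)} Suppose that $(\T^n,g,\sigma)$ has no conjugate points. If $s_0<1$, or if condition {\rm(b)} or {\rm(c)} of Theorem \ref{B} holds, then all magnetic geodesics are minimizing.

{\rm(ii)} For almost every $s>0$ the following is true: if $(\T^n,g,\sigma/s)$ has no conjugate points, then all its magnetic geodesics are minimizing.
\end{Theorem}

\begin{proof}[Proof of {\rm(i)}]
In each case we find a smooth function $h$ on $[1,\infty)\times S_o\R^n$ such that
\begin{equation}\label{proper}
h(t,v)\to\infty\ \text{ as }t\to\infty,\text{ uniformly in }v,\qquad |dh(\xi)|\le C|dE(\xi)| .
\end{equation}
Let $\xi=(\tau,\eta)$, and let $x$ and $y$ be as in \eqref{dE}.

If $s_0<1$, choose $\alpha$ periodic with $\max|\alpha|<1$. Then $h=a$ satisfies \eqref{proper} by \eqref{gauss}.

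If (c) holds, then $|x(t)|\le Ct|y(t)|$ by \eqref{jacobi}. So $|\tau|\le Ct|dE(\xi)|$ for $t\ge1$, and we take $h=\log t$.

If (b) holds, take $h(t,v)=\int_0^t\lambda(F)(\phi_rv)\,dr$. Since $L_F\lambda=d(\lambda(F))$,
$$
dh(\xi)=\lambda\big(\tau F+d\phi_t(\eta)\big)-\lambda(\eta).
$$
The vector $d\phi_t(\eta)-x(t)F$ has horizontal part $y(t)$ and vertical part $(D_ty)^\perp(t)$. Hence
$$
|dh(\xi)|\le C\big(|\tau+x(t)|+|y(t)|+|y'(t)|+|y'(0)|\big),
$$
and \eqref{proper} follows from Lemma \ref{estimates} and \eqref{dE}.

Now put $\exp_o(tv)=E(t,v)$ and $\exp_o(0)=o$. As $E$ is smooth up to $t=0$ and $E(t,v)=o+tv+O(t^2)$, this map is $C^1$, and its differential at $0$ is the identity. So $\exp_o:T_o\R^n\to\R^n$ is a local diffeomorphism. By \eqref{proper}, a partial lift of a path of finite length stays in a compact set, and can therefore be continued. Thus all piecewise $C^1$ paths lift, and $\exp_o$ is a covering, hence a diffeomorphism.

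The function $b=a\circ E^{-1}$, with $b(o)=0$, is continuous on $\R^n$. By \eqref{gauss} it satisfies $|db+\alpha|=1$ away from $o$. So $b$ is locally Lipschitz, and every curve from $o$ to $\gamma_v(t)$ has action at least $b(\gamma_v(t))=a(t,v)$. Since $o$ is arbitrary, (i) follows.
\end{proof}

For (ii) we use the monotonicity argument of Struwe \cite{S}. Its use to produce conjugate points is due to Contreras \cite{C}. We give the details because our $\sigma$ need not be exact on the torus.

Fix $p\ne q$ in $\R^n$, and let $\mathcal P$ be the affine Hilbert space of $H^1$ curves $c:[0,1]\to\R^n$ from $p$ to $q$. Put
$$
L(c)=\Big(\int_0^1|\dot c|^2\Big)^{1/2},\qquad S_s(c)=sL(c)-\int_c\alpha .
$$
These functionals are smooth. The functional $L$ is bounded away from zero, and a subset of $\mathcal P$ is bounded if and only if $L$ is bounded on it. We have $L(c)\ge\operatorname{length}(c)$, with equality exactly for curves of constant speed. On such curves $S_s/s$ is the action of $(g,\sigma/s)$. The Euler--Lagrange equation of $S_s$ is $sD_t\dot c=L(c)\Omega\dot c$. So the critical points of $S_s$ are the magnetic geodesics of $(g,\sigma/s)$ from $p$ to $q$, parametrized with constant speed.

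\begin{Lemma}\label{PS}
Every bounded sequence $c_j\in\mathcal P$ with $dS_s(c_j)\to0$ has a convergent subsequence.
\end{Lemma}

\begin{proof}
We may assume that $\xi_j=c_j-c\to0$ weakly in $H^1$ and uniformly, for some $c\in\mathcal P$. In the coordinates of $\R^n$,
$$
dS_s(c_j)\xi_j=\frac{s}{L(c_j)}\int_0^1\Big(g_{c_j}(\dot c_j,\dot\xi_j)+\tfrac12(\partial_{\xi_j}g)_{c_j}(\dot c_j,\dot c_j)\Big)-\int_0^1\sigma_{c_j}(\xi_j,\dot c_j).
$$
The left side tends to zero, and so do the terms containing $\xi_j$ undifferentiated. Hence $\int g_{c_j}(\dot c_j,\dot\xi_j)\to0$. Also $\int g_{c_j}(\dot c,\dot\xi_j)\to0$ by weak convergence. Subtracting, we get $\dot\xi_j\to0$ in $L^2$.
\end{proof}

\begin{Lemma}\label{barrier}
Suppose that $(\T^n,g,\sigma/s)$ has no conjugate points. Then every critical point $z$ of $S_s$ is a strict local minimum. Moreover, the infimum of $S_s$ over each sufficiently small sphere about $z$ is greater than $S_s(z)$.
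\end{Lemma}

\begin{proof}
We may take $s=1$. Extend the magnetic geodesic $z$ backwards for unit time, to a point $o$. Then $z=E\circ\hat z$, where $\hat z$ is a compact segment of a line $v=\mathrm{const}$. As $E$ is a local diffeomorphism, every $c\in\mathcal P$ uniformly close to $z$ has a lift with the same endpoints as $\hat z$. By \eqref{calib},
$$
S_1(c)\ge A(c)\ge A(z)=S_1(z).
$$
If equality holds throughout, then $c$ is a monotone reparametrization of $z$ with constant speed, so $c=z$.

Suppose that the infimum over a small sphere equals $S_1(z)$. Apply Ekeland's variational principle in the closed ball of twice the radius. It gives a sequence whose distance to the sphere tends to zero, along which $S_1\to S_1(z)$ and $dS_1\to0$. By Lemma \ref{PS} the value $S_1(z)$ is attained on the sphere, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}{\rm(ii)}]
For each pair of distinct points $p,q\in\mathbb Q^n$ choose a countable dense subset $\mathcal D\subset\mathcal P$. For $c_0,c_1\in\mathcal D$ put
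$$
m(s)=\inf_{\Gamma}\max_{\Gamma}S_s,
$$
where $\Gamma$ runs over the paths in $\mathcal P$ from $c_0$ to $c_1$. These countably many functions are finite and nondecreasing. Hence at almost every $s$ all of them are differentiable. Fix such an $s$ and write $S=S_s$. Suppose that $(g,\sigma/s)$ has no conjugate points and that some segment $\gamma_v|_{[0,t]}$ is not minimizing.

Not being minimizing is an open condition on $(o,t,v)$, and the map $(o,t,v)\mapsto(o,\gamma_v(t))$ is open. So we may assume that the endpoints $p,q$ of the segment are distinct and rational. Then $S$ has a critical point $z$ that is not a global minimum. By Lemma \ref{barrier} there is a ball about $z$ on which $S\ge S(z)$, and on whose boundary $S\ge S(z)+\delta$ for some $\delta>0$. Choose $c_0\in\mathcal D$ in this ball with $S(c_0)<S(z)+\delta$, and $c_1\in\mathcal D$ with $S(c_1)<S(z)$. Then
$$
m:=m(s)>\max\{S(c_0),S(c_1)\}.
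$$

By differentiability there is $C_0>0$ such that, for each small $\varepsilon>0$, some path $\Gamma_\varepsilon$ from $c_0$ to $c_1$ satisfies $S+\varepsilon L\le m+C_0\varepsilon$. Thus, on $\Gamma_\varepsilon$,
\begin{equation}\label{struwe}
S\le m+C_0\varepsilon,\qquad\text{and}\qquad L\le C_0+1\ \text{ wherever }S\ge m-\varepsilon .
\end{equation}

Let $B$ be the closed 1-neighborhood of $\{L\le C_0+1\}$. The critical points in $B$ with value $m$ form a compact set by Lemma \ref{PS}. They are strict local minima with the same value, so there are finitely many. Surround them by open balls that do not contain $c_0$ and on whose boundaries $S\ge m+\delta'$, where $\delta'>0$. Let $O$ be the union of these balls. A path that starts at $c_0$ and has $S<m+\delta'$ never enters $O$. By Lemma \ref{PS} there is $\kappa\in(0,1)$ such that $S(c_0),S(c_1)<m-2\kappa$ and
$$
\|\nabla S\|\ge\kappa\qquad\text{on }\{c\in B\setminus O:\ |S(c)-m|\le\kappa\}.
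$$

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,m-2\kappa]$ and to $1$ on $[m-\kappa,\infty)$. Take $\varepsilon$ with $C_0\varepsilon<\min(\delta',\kappa^2/2)$, and move $\Gamma_\varepsilon$ for unit time along the vector field
$$
-\chi(S)\frac{\nabla S}{1+\|\nabla S\|}.
$$
The endpoints are fixed and $S$ does not increase, so the moving path never meets $O$. Points that start with $S<m-\varepsilon$ keep this property. The other points stay in $B$, by \eqref{struwe} and because the speed is at most $1$. Along their trajectories $S$ decreases at a rate of at least $\kappa^2/2$ as long as $S\ge m-\kappa$. So they end with
$$
S\le\max\{m-\kappa,\ m+C_0\varepsilon-\kappa^2/2\}<m.
$$
The resulting path contradicts the definition of $m$.
\end{proof}

\section{Calibrating forms}
Throughout this section we assume that all magnetic geodesics of $(\T^n,g,\sigma)$ are minimizing. Then every closed curve in $\R^n$ has nonnegative action. Otherwise, by running many times around it, we could join any two points with arbitrarily negative action.

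\begin{Lemma}\label{exact}
The form $\sigma$ is exact on $\T^n$.
\end{Lemma}

\begin{proof}
Write $\sigma=\sum_{i<j}b_{ij}\,dx^i\wedge dx^j+d\beta$, with constants $b_{ij}$ and a periodic form $\beta$. The boundary of a square of side $R$ in the $(x^i,x^j)$-plane, suitably oriented, has action $-|b_{ij}|R^2+O(R)$. So $b_{ij}=0$.
\end{proof}

From now on $\alpha$ is periodic. The magnetic flow preserves the Liouville probability measure $\mu$ on $S\T^n$. By Birkhoff's theorem, the limits
\begin{equation}\label{birkhoff}
\rho(v)=\lim_{t\to\infty}\frac{\gamma_v(t)-\gamma_v(0)}t\in\R^n,\qquad
\bar\alpha(v)=\lim_{t\to\infty}\frac1t\int_0^t\alpha(\dot\gamma_v)\,d\tau
\end{equation}
exist for almost every $v$. We regard $p\in(\R^n)^*$ as a constant 1-form on $\T^n$. The next lemma is a version of the standard duality between minimal action and subsolutions of the Hamilton--Jacobi equation (cf.\ \cite{BI,CIPP}).

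\begin{Lemma}\label{dual}
If the limits \eqref{birkhoff} exist at $v$, then there are $p_v\in(\R^n)^*$ and a Lipschitz function $u_v$ on $\T^n$ such that
$$
\bar\alpha(v)+p_v(\rho(v))=1
$$
and the form $w_v=\alpha+p_v+du_v$ satisfies $|w_v|\le1$ almost everywhere on $\T^n$.
\end{Lemma}

\begin{proof}
Let $\Phi(x,y)$ be the infimum of the action over curves from $x$ to $y$ in $\R^n$. It is invariant under simultaneous integer translations and satisfies the triangle inequality. Also $\Phi(x,y)\le C|x-y|$ and $\Phi(x,y)+\Phi(y,x)\ge0$. Hence $\Phi$ is Lipschitz, and $\Phi(x,x+\xi)-\Phi(0,\xi)$ is bounded uniformly in $x$ and $\xi$. It follows that
$$
N(\xi)=\limsup_{t\to\infty}\frac{\Phi(0,t\xi)}t
$$
is finite, positively homogeneous and subadditive, and that $N(k)\le\Phi(0,k)$ for $k\in\Z^n$. Since $\gamma_v$ is minimizing,
$$
N(\rho(v))=\lim_{t\to\infty}\frac1t\,\Phi(\gamma_v(0),\gamma_v(t))=1-\bar\alpha(v).
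$$

By the Hahn--Banach theorem there is a linear function $p=p_v\le N$ with $p(\rho(v))=N(\rho(v))$. Put
$$
b(y)=\inf_{k\in\Z^n}\big(p(k)+\Phi(k,y)\big).
$$
We have $p(k)+\Phi(k,0)=\Phi(0,-k)-p(-k)\ge0$, so $b$ is finite and Lipschitz. Further, $b(y+k)=b(y)+p(k)$, so $u_v=b-p$ is periodic. Finally, $b(z)-b(y)\le\Phi(y,z)$. Wherever $b$ is differentiable, this gives $db(\xi)\le|\xi|-\alpha(\xi)$ for all $\xi$, that is, $|\alpha+db|\le1$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}
\subsection{The minimizing case}
Assume condition (a) of Theorem \ref{B}, so that Section 5 applies. We regard a bounded measurable 1-form $w$ on $\T^n$ as an element of $L^2(S\T^n,\mu)$. Integration over the fibers gives
\begin{equation}\label{fiber}
\int w\,d\mu=0,\qquad \|w\|^2=\frac1{n\operatorname{vol}(\T^n)}\int_{\T^n}|w|^2\,d\operatorname{vol}.
\end{equation}

Let $P$ be the orthogonal projection onto the flow invariant functions. It preserves integrals. By the ergodic theorem, $P\alpha=\bar\alpha$ and $Pp=p\circ\rho$ for $p\in(\R^n)^*$. If $u$ is smooth, then $du$ is a derivative along the flow, so $P(du)=0$. By approximation in $H^1$, the same holds for Lipschitz $u$.

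The functions $p\circ\rho$ form a space of dimension $d\le n$. Let $f_1,\dots,f_d$ be an orthonormal basis of it, put $f=(f_1,\dots,f_d)$, and let $f_0$ be the component of $\bar\alpha$ orthogonal to it. By \eqref{fiber}, all of $f_0,\dots,f_d$ have mean zero. There is an affine map $Q:(\R^n)^*\to\R^d$ such that
\begin{equation}\label{decomp}
\bar\alpha+p\circ\rho=f_0+Q(p)\cdot f .
\end{equation}
Both sides are affine in $p$, so \eqref{decomp} holds pointwise, for all $p$ at once, on a set of full measure.

Take $v$ in this set, and let $p_v$ and $w_v$ be given by Lemma \ref{dual}. Then $Pw_v=f_0+Q(p_v)\cdot f$, and by \eqref{fiber}
\begin{equation}\label{bessel}
\|f_0\|^2+|Q(p_v)|^2=\|Pw_v\|^2\le\|w_v\|^2\le\frac1n .
\end{equation}
Thus $|Q(p_v)|\le R$, where $R=(1/n-\|f_0\|^2)^{1/2}$ does not depend on $v$. Now evaluate \eqref{decomp}, with $p=p_v$, at the point $v$ itself:
\begin{equation}\label{point}
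1=f_0(v)+Q(p_v)\cdot f(v)\le f_0(v)+R|f(v)| .
\end{equation}
Integrating the outer inequality, we obtain
$$
1\le R\int|f|\,d\mu\le R\Big(\int|f|^2d\mu\Big)^{1/2}=\Big(\frac dn\Big)^{1/2}\big(1-n\|f_0\|^2\big)^{1/2}\le1 .
$$
So equality holds throughout. This means that $d=n$, $f_0=0$, $R=n^{-1/2}$, and $|f|=n^{1/2}$ almost everywhere.

By \eqref{point}, we now have $Q(p_v)=f(v)/n$ for all $v$ in a set $G$ of full measure on which $|f|=n^{1/2}$. For these $v$ equality holds in \eqref{bessel}, and hence
\begin{equation}\label{invariant}
w_v=Pw_v=\frac1n\sum_{i=1}^nf_i(v)f_i\qquad\text{in }L^2(S\T^n,\mu).
\end{equation}
The affine hull of $f(G)$ contains $\int f\,d\mu=0$. So there are finitely many $v_j\in G$ and real numbers $t_j$ with $\sum t_j=1$ and $\sum t_jf(v_j)=0$. By \eqref{invariant}, $\sum t_jw_{v_j}=0$, that is,
$$
\alpha=-\sum_jt_j\,(p_{v_j}+du_{v_j})\qquad\text{almost everywhere on }\T^n .
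$$
The right side is closed in the sense of distributions. Therefore $\sigma=d\alpha=0$.

The magnetic geodesics are now the geodesics of $g$. They minimize length in $\R^n$, so they have no conjugate points, and $g$ is flat by \cite{BI}. This proves Theorem \ref{B} under condition (a). Conditions (b) and (c) imply (a) by Theorem \ref{minimal}(i); note that (c) itself excludes conjugate points. \qed

\subsection{Necessity in Theorem \ref{A}}
By Section 2 we may assume that $U=0$. If $\sigma=0$ and $g$ is flat, put $\mathcal E=\varnothing$. Otherwise let $\mathcal E$ be the set of all $s>0$ for which $(\T^n,g,\sigma/s)$ has no conjugate points. This set is closed by Section 3. By Theorem \ref{B}(a), for every $s$ the system $(g,\sigma/s)$ has a geodesic that is not minimizing. Hence $\mathcal E$ has measure zero by Theorem \ref{minimal}(ii). The critical value of $(g,\sigma/s)$ is $s_0/s$, so by Theorem \ref{minimal}(i) the set $\mathcal E$ contains no $s>s_0$.

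\subsection{Sufficiency in Theorem \ref{A}}
If $\sigma=0$ and $e^{-2U}g$ is flat, then \eqref{change} is the geodesic flow of a flat torus, which has no conjugate points. \qed

\section{Proof of Theorem \ref{C}}
Suppose that $\theta$ is closed, and write locally $\theta=-dU$. The sectional curvature of $e^{-2U}g$ on a plane $\Pi$ equals $e^{2U}\hat K(\Pi)$, where
\begin{equation}\label{weyl}
\hat K(\Pi)=K(\Pi)-\tr_\Pi\nabla\theta-|\e_{\perp}|^2 .
\end{equation}
Here $K$ is the sectional curvature of $g$, and $\e_\perp$ is the component of $\e$ orthogonal to $\Pi$. This is the Weyl sectional curvature used by Wojtkowski \cite[(3.5)]{W}.

The last term in \eqref{weyl} can absorb positive curvature. For example, take $g=dx^2+h$ on $S^1\times\T^{n-1}$ and $\theta=k\,dx$. Then $\hat K\le0$ as soon as the sectional curvature of $h$ is at most $k^2$. This already gives, for all $n\ge3$, thermostats with $\sigma=0$ and without conjugate points whose metrics are not conformally flat. But $\hat K$ vanishes on some planes at every point, which leaves no room for a magnetic field. We create a region with $\hat K<0$ by closing a hyperbolic cusp with a warped product, as in the $2\pi$ theorem of Gromov and Thurston (see \cite{BH}). Because of the field $\e$, we need no condition on the length of the meridian.

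\subsection{The hyperbolic part}
Choose a closed 1-form $\theta_0$ on $M$ and a knot over which its integral is nonzero. By Myers \cite{M}, together with Thurston's hyperbolization theorem \cite{T}, every knot in a closed connected oriented 3-manifold is homotopic to a knot whose complement has a complete hyperbolic metric of finite volume. We replace our knot by such a knot. The complement has a cusp $(-1,\infty)\times\R^2/\Lambda$ with metric
$$
d\rho^2+e^{-2\rho}(dx^2+dy^2).
$$
Let $M_0$ be the compact manifold left after removing $\{\rho>0\}$. Then $M$ is obtained from $M_0$ by attaching a solid torus whose meridian is a primitive vector of $\Lambda$. After a rotation of $\R^2$ this vector is $(0,l)$, with $l>0$.

On the cusp, $\theta_0$ is cohomologous to a nonzero constant form that vanishes on $(0,l)$. Multiplying $\theta_0$ by a constant and adding an exact form on the knot complement, we may assume that $\theta_0=dx$ for $\rho>-1/2$.

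Let $g$ be the hyperbolic metric on $M_0$, and put $\theta=k\theta_0$ with $k>0$ small. By \eqref{weyl}, $\hat K=-1+O(k)<0$ on $M_0$.

\subsection{The solid torus}
For $\rho\ge0$ we take
$$
g=d\rho^2+b(\rho)^2dx^2+r(\rho)^2dy^2,\qquad\theta=k\,dx .
$$
In this subsection primes denote ordinary derivatives. Let $(\nu_\rho,\nu_x,\nu_y)$ be the unit normal of a plane $\Pi$ in the frame $\partial_\rho$, $\partial_x/b$, $\partial_y/r$. Then
$$
K(\Pi)=-\frac{b'r'}{br}\nu_\rho^2-\frac{r''}r\nu_x^2-\frac{b''}b\nu_y^2,\qquad|\e_\perp|^2=\frac{k^2}{b^2}\nu_x^2 .
$$
In the same frame, the only nonzero entries of $\nabla\theta$ are the $(\rho,x)$ and $(x,\rho)$ entries, both equal to $-kb'/b^2$. Hence $\tr_\Pi\nabla\theta=2kb'\nu_\rho\nu_x/b^2$, and
\begin{equation}\label{squares}
-\hat K(\Pi)=\frac{(b'\nu_\rho+k\nu_x)^2}{b^2}+\frac{b'}b\Big(\frac{r'}r-\frac{b'}b\Big)\nu_\rho^2+\frac{r''}r\nu_x^2+\frac{b''}b\nu_y^2 .
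\end{equation}

Let $\chi$ be a smooth nonincreasing function, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Put
$$
b(\rho)=1-\int_0^\rho\chi(\tau)e^{-\tau}\,d\tau .
$$
Then $b\ge e^{-\rho}$, with equality near $0$. Also $b''\ge0$ and $-1\le b'/b\le0$. On $[0,2]$ put $r=e^{-\rho}$. Each term of \eqref{squares} is then nonnegative on $[0,2]$.

For $\rho\ge1$ the function $b$ is constant. With $\kappa=k/b(1)$, formula \eqref{squares} becomes
$$
-\hat K(\Pi)=\Big(\frac{r''}r+\kappa^2\Big)\nu_x^2 .
$$
So we must continue $r$ with $r''+\kappa^2r\ge0$ until it closes up. Put
$$
r_1(\rho)=e^{-\rho},\qquad r_2(\rho)=\frac{2\pi}{l\kappa}\sin\kappa(\rho-2),\qquad\rho_*=2+\frac\pi\kappa .
$$
If $k$ is small, $\Delta=r_1-r_2$ is positive at $2$ and negative at $2+\pi/(2\kappa)$. Let $\psi$ be a smooth convex function that equals $|t|$ outside a small neighborhood of $0$. Then $|\psi'|\le1$ and $\psi(t)\ge|t|\ge t\psi'(t)$. Define
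$$
r=\tfrac12\big(r_1+r_2+\psi(\Delta)\big)\quad\text{on }\Big[2,2+\frac\pi{2\kappa}\Big],\qquad r=r_2\quad\text{on }\Big[2+\frac\pi{2\kappa},\rho_*\Big].
$$
If the neighborhood is small enough, $r$ is smooth, and it is positive on $[0,\rho_*)$. On the second interval $r''+\kappa^2r=0$. On the first,
$$
2(r''+\kappa^2r)=\big(1+\psi'(\Delta)\big)(1+\kappa^2)r_1+\psi''(\Delta)(\Delta')^2+\kappa^2\big(\psi(\Delta)-\Delta\psi'(\Delta)\big)\ge0 .
$$

Collapse the $y$-circles at $\rho=\rho_*$. Near $\rho_*$, the metric $d\rho^2+r^2dy^2$, with $y$ taken modulo $l$, is that of a round sphere of curvature $\kappa^2$ near a pole. The group $\Lambda/\Z(0,l)$ acts freely and isometrically on the product of this cap with the $x$-line. Hence $g$ and $\theta$ extend smoothly over the solid torus with meridian $(0,l)$.

We have obtained a metric $g$ and a closed form $\theta$ on $M$, with $\hat K\le0$ everywhere and $\hat K<0$ on $M_0$. For $\rho>1$ the metric is locally the product of a line and a surface whose curvature $-r''/r$ takes both values $-1$ and $\kappa^2$. The Cotton tensor of such a product vanishes only if the curvature of the surface is constant. So $g$ is not locally conformally flat.

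\subsection{The magnetic field}
Choose a function $\varphi$ supported in the interior of $M_0$ with $\theta\wedge d\varphi\not\equiv0$, and put
$$
\sigma=\varepsilon\,\theta\wedge d\varphi .
$$
Then $d\sigma=0$ and $\theta\wedge\sigma=0$, so the thermostat is locally Hamiltonian.

On the universal cover write $\theta=-dU$. Let $\K$ be the operator \eqref{curv} of the magnetic system $(e^{-2U}g,e^{-U}\sigma)$, evaluated at $e^Uv$, where $v$ is a $g$-unit vector. The operator $e^{-2U}\K$ does not change when a constant is added to $U$, so it descends to $SM$. It depends continuously on $\varepsilon$, and is independent of $\varepsilon$ outside $M_0$. For $\varepsilon=0$ its quadratic form with respect to $g$ is $y\mapsto\hat K(v\wedge y)|y|^2$, which is nonpositive everywhere and negative definite over $M_0$. Since $M_0$ is compact, $\K\le0$ everywhere for small $\varepsilon\ne0$.

For such $\varepsilon$, every solution of $y''+\K y=0$ satisfies $(|y|^2)''=2|y'|^2-2\langle\K y,y\rangle\ge0$. Hence a nontrivial solution cannot vanish twice. By \eqref{dE} and Section 2, the thermostat $(M,g,\sigma,\e)$ has no conjugate points. \qed

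\end{document}
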